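\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\Op}{O_\prec}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{The Fyodorov--Hiary--Keating law for unitary matrices\\ with random phases and for quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
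Let $W$ be a deterministic unitary matrix of mean-field type, such as the Fourier matrix, and let $D$ be a diagonal matrix of independent uniform phases. We prove that the maximum of the log-characteristic polynomial of $DW$, centered by $\sqrt{2/\beta}(\log N-\frac34\log\log N)$, converges in distribution. The limit depends on $W$ only through its symmetry class and two scalars. For explicit Hadamard matrices it is the sum of two Gumbel variables predicted by Fyodorov, Hiary and Keating, a law previously established only for the circular ensembles. The same law follows for the secular functions of deterministic quantum graphs. We also determine the largest displacement of an eigenvalue up to $O(1/N)$, and prove convergence to Gaussian multiplicative chaos.

The proofs rely on a martingale of scattering matrices, obtained by revealing the phases in random order, and on relaxation of Dyson Brownian motion.
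\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The limit law beyond solvable models.}
For a unitary matrix $U$ with eigenangles $0\le\theta_1\le\dots\le\theta_N<2\pi$, set
\[
L_U(z)=\sum_{j=1}^N\log(1-ze^{i\theta_j})\quad(|z|\le1),\qquad m_N=\sqrt{\tfrac2\beta}\Big(\log N-\tfrac34\log\log N\Big).
\]
Fyodorov, Hiary and Keating (FHK) predicted \cite{FHK} that for Haar-distributed $U$ and $\beta=2$,
\begin{equation}\label{FHK}
\max_{|z|=1}\re L_U(z)-m_N\ \xrightarrow{\ (d)\ }\ C_\beta+\frac{\mathsf G+\mathsf G'}{\sqrt{2\beta}},
\end{equation}
where $\mathsf G,\mathsf G'$ are independent standard Gumbel variables. They proposed this as a model for the Riemann zeta function in short intervals. For the circular $\beta$-ensembles (C$\beta$E), \eqref{FHK} is now a theorem \cite{CMN,PZ,LNPZ}. Its proof rests on the independence of the Verblunsky coefficients, which is special to these ensembles.

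The relevance of \eqref{FHK} to other systems depends on its universality. Bourgade, Lopatto and Zeitouni \cite{BLZ} opened this question. They found the first order of the maximum for Wigner matrices, and coupled the maxima of Gaussian-divisible and Gaussian matrices up to a tight error. The limit law requires much finer information: all scales must be compared with total error $o(1)$, and $C_\beta$ is decided by the individual eigenvalues near exceptional points of the spectrum.

\medskip\noindent{\bf Problem.} {\it Prove \eqref{FHK}, with the same constant, for a class of models with no integrable structure. Ideally the class should contain deterministic systems in which, as for the zeta function, only the position of the interval is random.}\medskip

We solve this problem for the matrices
\begin{equation}\label{model}
U=DW,\qquad D=\diag(\zeta_1,\dots,\zeta_N),
\end{equation}
where $W$ is a deterministic unitary matrix and the $\zeta_j$ are independent and uniform on the unit circle $\T$. These are the unitary stochastic ensembles of quantum chaos \cite{KS,Tanner}. They contain only $N$ random variables, against order $N^2$ for a Wigner matrix.

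\subsection{Results.}
We write $\circ$ for the entrywise product, $\|\cdot\|$ for the operator norm, and $J$ for the matrix with all entries $1/N$. Fix $\fa\in(0,1/4]$ and a sequence $K_N=N^{o(1)}$.

\begin{definition}\label{def}
A unitary matrix $W$, with $M=W\circ\overline W$, is \emph{admissible of class} $\beta\in\{1,2\}$ if:
\begin{itemize}
\item[(A1)] $|W_{ij}|\le K_NN^{-1/2}$ for all $i,j$;
\item[(A2)] $\|M-J\|\le N^{-\fa}$ and $\|W\circ W^T\|\le N^{-\fa}$;
\item[(A3)] $W=W^T$ if $\beta=1$, and $\|W\circ W^*\|\le N^{-\fa}$ if $\beta=2$.
\end{itemize}
We set $v(W)=(\tr M,\tr M^2)$ and $v^\beta=(2/\beta,2/\beta)$.
\end{definition}

The first bound in (A2) is a spectral gap for the Markov chain $M$. The second makes $\tr U^2$ asymptotically Gaussian. Condition (A3) says that time reversal is either a symmetry or fully broken.

If all $|W_{ij}|=N^{-1/2}$, then $M=J$ and $v(W)=(1,1)$. The Fourier matrix is admissible of class $1$, since for it $\|W\circ W^T\|\le\sqrt{2/N}$. For a prime $N\equiv5\pmod 6$, the Hadamard matrix
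\begin{equation}\label{cubic}
W_{jk}=N^{-1/2}\exp(2\pi i j^3k/N)
\end{equation}
is admissible of class $2$ when $N$ is large, with $\fa=1/5$ and $v(W)=v^\beta$. Indeed, if $K$ is $W\circ W^T$ or $W\circ W^*$, Weil's bound for cubic exponential sums shows that the off-diagonal entries of $KK^*$ are at most $2N^{-3/2}$.

In all statements of this subsection, $W=W_N$ is admissible of class $\beta$, $v(W_N)\to v=(v_1,v_2)\in[0,\infty)^2$, and $U$ is given by \eqref{model}. We denote by $\mathsf C$ a matrix from the C$\beta$E. With $g_k$ independent standard complex Gaussians, let
\[
Y_v(z)=\sqrt{v_1}\,g_1z+\sqrt{v_2/2}\,g_2z^2,
\]
and let $\mathscr M$ be the critical Gaussian multiplicative chaos on $\T$ of the field $2\re\sum_{k\ge3}g_kz^k/\sqrt k$; see \cite{JS}.

\begin{theorem}\label{thm:max}
{\rm(i)} If $v=v^\beta$, then \eqref{FHK} holds, with the same constant $C_\beta$ as for the C$\beta$E.

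{\rm(ii)} There is $A_\beta>0$, depending only on $\beta$, such that for any $v$ and any $x\in\mathbb R$,
\[
\lim_{N\to\infty}\PP\Big(\max_{\T}\re L_U-m_N\le x\Big)=\E\exp\Big(-A_\beta e^{-\sqrt{2\beta}x}\int_\T e^{\sqrt{2\beta}\re Y_v}\,d\mathscr M\Big).
\]
\end{theorem}

We turn to deterministic systems. Given lengths $l=\diag(l_1,\dots,l_N)$, let $\mathcal Z_N(E)=\det(1-e^{iEl}W)$. Its zeros are the eigenvalues of the self-adjoint operator $-i\,d/dx$ on $\bigoplus_jL^2[0,l_j]$ with boundary condition $(f_j(0))_j=W(f_j(l_j))_j$. It is also the secular function of the star graph with edge lengths $l_j/2$ and central scattering matrix $W$.

\begin{corollary}\label{cor:graph}
Let the $l_j$ be rationally independent with $|l_j-1|\le N^{-3}$, and let $E$ be uniform on $[T,2T]$. As $T\to\infty$ and then $N\to\infty$,
\[
\max_{0\le h\le2\pi}\log|\mathcal Z_N(E+h)|-m_N
\]
converges in distribution to the limit in Theorem \ref{thm:max}. For the matrix \eqref{cubic} this is the FHK law \eqref{FHK} with $\beta=2$.
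\end{corollary}

Our second theorem gives optimal rigidity. Let $\bar\theta_j=\frac{2\pi}N(j-\frac{N+1}2)+\frac1N\sum_k\theta_k$ be the equally spaced configuration with the same center of mass as the spectrum.

\begin{theorem}\label{thm:rig}
The sequence $\frac N2\max_j|\theta_j-\bar\theta_j|-m_N$ is tight. If $v=v^\beta$, the L\'evy distance between its law and the law of the same variable for $\mathsf C$ tends to $0$.
\end{theorem}

Both theorems come from one comparison. An \emph{observable} is a functional of $h:\T\to\mathbb C$ of the form
\begin{equation}\label{obs}
F(h)=\frac1\gamma\log\int_\T e^{\gamma(\re(\sigma h)+f)},\qquad \gamma\in(0,\infty],\quad\sigma\in\{1,i,-i\},\quad f\in C(\T,\mathbb R).
\end{equation}
The integral is for the uniform probability measure, and $\gamma=\infty$ stands for the essential supremum of $\re(\sigma h)+f$.

\begin{theorem}\label{thm:comp}
Let $\mathbf F=(F_1,\dots,F_p)$ be observables and $\chi:\mathbb R^p\to\mathbb R$ be bounded and Lipschitz. Let $v',v''\in[0,\infty)^2$ satisfy $v+v'=v^\beta+v''$, and take $Y_{v'},Y_{v''}$ independent of the matrices. Then
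\[
\sup_{m\in\mathbb R^p}\big|\E\chi(\mathbf F(L_U+Y_{v'})-m)-\E\chi(\mathbf F(L_{\mathsf C}+Y_{v''})-m)\big|\to0 .
\]
\end{theorem}

\begin{corollary}\label{cor:gmc}
Let $v=v^\beta$ and $0<\gamma<\sqrt{2\beta}$. The measure on $\T$ with density $|\det(1-zU)|^\gamma/\E|\det(1-\mathsf C)|^\gamma$ converges in law to the Gaussian multiplicative chaos of the field $\gamma\re\sum_{k\ge1}\sqrt{2/(\beta k)}\,g_kz^k$.
\end{corollary}

\subsection{Related Works.}
For the CUE, the first two orders in \eqref{FHK} were found in \cite{ABB,PZ0}. For all $\beta$, tightness is due to Chhaibi, Madaule and Najnudel \cite{CMN} and convergence to Paquette and Zeitouni \cite{PZ}. The limit was identified by Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}. These three results, and the chaos convergence of \cite{LN}, are the base point of our comparison.

Outside the circular ensembles, the first order is known for Wigner matrices and $\beta$-ensembles \cite{BLZ} and for matrices with i.i.d.\ entries \cite{CL}. The second order is known for random Jacobi matrices \cite{AZ}, and tightness for the zeta function \cite{ABR}.

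The model \eqref{model} arose from the quantum graphs of Kottos and Smilansky \cite{KS}. Tanner \cite{Tanner} conjectured that a spectral gap for $M$ leads to random matrix statistics, and star graphs with Fourier scattering are a standard numerical test \cite{GS}. The survey \cite{BG} describes the physics literature. On the rigorous side, \cite{AF} treats the macroscopic scale for related models, and \cite{MO} studies mesoscopic linear statistics when the graph or its scattering matrices are random. We did not find in the literature a local law for \eqref{model}, or the first order of its maximum.

\subsection{Proof Ideas.}
The outline is the dynamical one of \cite{BLZ}: a local law, relaxation of Dyson Brownian motion, and removal of the dynamics. The first and last steps need other arguments here, because each row of $U$ contains a single random variable and no moments can be matched.

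We reveal the phases in uniformly random order. When $n$ of them are still hidden, what remains of the system is described by an $n\times n$ unitary scattering matrix $S_n(z)$. Its entries and the log-determinant are exact martingales. The $3$-step transition probabilities of the chain $(|S_{ij}|^2)$ control the fluctuations of the $2$-step ones, and these control the fluctuations of the entries. A spectral gap therefore gives the optimal bound on the entries. Exchangeability of the order then shows that the bracket of the log-determinant is almost deterministic. So $L_U$ can be replaced by a Gaussian field at distance $t=N^{-1+\e}$ from $\T$.

Next we run Dyson Brownian motion for time $t$. Up to a reparametrization of the circle and an error $o(1)$, the resulting field is the sum of $L_U(e^{-t/2}z)$ and a field which is independent of $U$.

Finally, the law of $U$ is invariant under Brownian motion of the phases. Its generator acts on the eigenvalues like Dyson's, provided the eigenvectors have Gaussian empirical fourth moments. We prove this by following the fourth cumulant tensor of the scattering states along the martingale.

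Several ingredients are borrowed. The coupling of two Dyson Brownian motions is from \cite{BEYY}, the advection equation in Section \ref{sec:relax} is from \cite{Bou}, and the random shift of the spectral parameter is from \cite{BLZ}. Comparing an exact symmetry with Dyson's generator goes back to \cite{BHKY}. Lindeberg replacement for a smoothed maximum appears in \cite{Cha,LLM}. Our martingale is related in spirit to the factorization of the CUE determinant \cite{BHNY}, to proofs of local laws by characteristics \cite{HL,vSW}, and to the use of matrix concentration for diagonal disorder \cite{BDH}.

\subsection{Further Comments.}
We work on the circle, where the limit law of the reference ensemble is available. Problem 1 of \cite{BLZ}, which concerns the real line, is not treated here. Assumption (A1) excludes graphs of bounded degree. The lengths in Corollary \ref{cor:graph} are nearly equal so that one matrix describes the whole interval.

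\subsection{Organization.}
Section \ref{sec:prelim} collects notation and known results. Section \ref{sec:local} proves the local law and Section \ref{sec:meso} the Gaussian replacement. Sections \ref{sec:relax} and \ref{sec:short} study Dyson Brownian motion. The main results are proved in Section \ref{sec:proof}. Appendix \ref{app} contains the eigenvector estimate used in Section \ref{sec:short}.

\section{Preliminary Results}\label{sec:prelim}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-C})$ for every $C$. We write $X\prec Y$ or $X=\Op(Y)$ if, for every $\delta>0$, $|X|\le N^\delta Y$ w.o.p. All estimates are uniform in the admissible matrix $W$ and in indices, times and spectral parameters. We may assume $K_N\ge\log N$.

Two standard facts are used without comment. A bound $\prec$ for a family with $N^C$-Lipschitz dependence on a parameter holds for all parameters at once, by a net argument. A bound $\prec$ on a quantity which is surely $O(N^C)$ can be integrated over a parameter, or in expectation.

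\subsection{Concentration.}
Consider a martingale with values in matrices of dimensions at most $N^C$, including vectors and scalars. Suppose its increments $\Delta_m$ satisfy $\|\Delta_m\|\le b$, and that the conditional expectations of $\|\Delta_m\|^2$ sum to at most $s^2$. By Freedman's inequality \cite{Tropp},
\begin{equation}\label{freedman}
\max_k\Big\|\sum_{m\le k}\Delta_m\Big\|\prec s+b .
\end{equation}
In our applications the hypotheses hold on predictable events of overwhelming probability, and we stop the martingale when one of them fails.

We also use Hoeffding's inequality \cite{Hoe}. Given a list of numbers bounded by $b$, the average over a uniform subset of size $d$ differs from the full average by $\Op(bd^{-1/2})$.

\subsection{Circular ensembles.}

\begin{theorem}\label{thm:known}
The C$\beta$E has the following properties.
\begin{itemize}
\item[(a)] \cite{CMN} For $\sigma\in\{1,\pm i\}$, the sequence $\sup_\T\re(\sigma L_{\mathsf C})-m_N$ is tight.
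\item[(b)] \cite[Theorem 1.1]{PZ}, \cite[Theorem 1.2]{LNPZ} The convergence \eqref{FHK} holds for $\mathsf C$.
\item[(c)] \cite[Theorem 1]{LN} The conclusion of Corollary \ref{cor:gmc} holds with $\mathsf C$ in place of $U$.
\end{itemize}
\end{theorem}

For Theorem \ref{thm:max}(ii), and nowhere else, we need the finer result from which (b) is derived in \cite[Section 1.3]{PZ}. Cut $\T$ into arcs of length $2\pi k/N$, and let $N\to\infty$ and then $k\to\infty$. The positions of the arcs and the centered maxima of $\re L_{\mathsf C}$ on them are approximated by a Poisson process with random intensity. This intensity is the product of a measure $\mathscr D_\infty$ on $\T$ and a deterministic measure with tail proportional to $e^{-\sqrt{2\beta}x}$. By \cite[Section 1.2]{LNPZ}, $\mathscr D_\infty$ is a constant multiple of the critical chaos of the limiting Gaussian field, that is, of $e^{\sqrt{2\beta}\re Y_{v^\beta}}\mathscr M$. For continuous $f$, the probability that no point lies above the graph of $x-f$ therefore gives
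\begin{equation}\label{tilted}
\PP\Big(\max_\T(\re L_{\mathsf C}+f)-m_N\le x\Big)\to\E\exp\Big(-A_\beta e^{-\sqrt{2\beta}x}\int e^{\sqrt{2\beta}(f+\re Y_{v^\beta})}d\mathscr M\Big).
\end{equation}

We realize $\mathsf C$ as $V$ for $\beta=2$ and as $VV^T$ for $\beta=1$, with $V$ Haar distributed. For an independent $D$, the spectra of $D\mathsf C$ and $\mathsf C$ have the same law. By the next lemma, everything we prove for \eqref{model} applies to $\mathsf C$.

\begin{lemma}\label{lem:cbe}
W.o.p., $\mathsf C$ is admissible of class $\beta$ and $v(\mathsf C)=v^\beta+o(1)$.
\end{lemma}

\begin{proof}
An $L$-Lipschitz function of $V$, for the Hilbert--Schmidt norm, deviates from its mean by $x$ with probability at most $Ce^{-cNx^2/L^2}$ \cite[Theorem 5.17]{Meckes}. Hence $|\mathsf C_{ij}|\le L:=N^{-1/2}\log N$ w.o.p.

Project each entry onto the disc of radius $L$, and let $K$ be any of the three entrywise products in Definition \ref{def}, formed with the projected entries. Then $V\mapsto K$ is $CL$-Lipschitz. A union bound over a net of $e^{CN}$ pairs of unit vectors gives $\|K-\E K\|\le N^{-1/3}$ w.o.p. Likewise $\|\diag\mathsf C\|_\HS$ and $\|\mathsf C\circ\mathsf C^T\|_\HS$, whose squares form $v(\mathsf C)$, are concentrated within $o(1)$.

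It remains to compute expectations. We have $\E\,\mathsf C_{ij}\mathsf C_{ji}=0$, and $\E\,\mathsf C_{ij}\overline{\mathsf C_{ji}}=\delta_{ij}/N$ if $\beta=2$. Moreover $\E|\mathsf C_{ij}|^2$ is $1/N$ for $\beta=2$ and $(1+\delta_{ij})/(N+1)$ for $\beta=1$, and $N^2\E|\mathsf C_{12}\mathsf C_{21}|^2\to2/\beta$.
\end{proof}

\section{Local Law}\label{sec:local}

\subsection{The scattering martingale.}
Let $k_1,\dots,k_N$ be a uniformly random ordering of $[N]=\{1,\dots,N\}$, independent of $D$. Let $B_n=\{k_1,\dots,k_n\}$, let $\Pi_n$ be the coordinate projection on $B_n$, and let $Z_n=D(1-\Pi_n)$. Time runs from $n=N$ down to $n=0$, with filtration $\mathcal F_n=\sigma(k_m,\zeta_{k_m}:m>n)$ and conditional expectation $\E_n$. In the step from $n$ to $n-1$ we write $k=k_n$. Given $\mathcal F_n$, the pair $(k,\zeta_k)$ is uniform on $B_n\times\T$.

For $|z|\le1$ define
\[
G_n(z)=(1-zWZ_n)^{-1}zW,\qquad S_n=\Pi_nG_n\Pi_n,\qquad L_n(z)=\log\det(1-zZ_nW).
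\]
For fixed $z$ the inverse exists almost surely. We have $G_N=zW$, $L_N=0$ and $L_0=L_U$. We often omit the index $n$. The rank-one perturbation formulas give
\begin{equation}\label{step}
(G_{n-1})_{ij}=G_{ij}+\xi G_{ik}G_{kj},\qquad L_{n-1}=L_n+\log(1-\zeta_kG_{kk}),\qquad \xi=\frac{\zeta_k}{1-\zeta_kG_{kk}}.
\end{equation}
A tilde denotes the same quantities at a second point $w$, and $\omega=z\bar w$. Averaging over $\zeta_k$ alone,
\begin{equation}\label{xi}
\E_\zeta\,\xi=\E_\zeta\,\xi\tilde\xi=0,\qquad \E_\zeta\,\xi\overline{\tilde\xi}=\big(1-G_{kk}\overline{\tilde G_{kk}}\big)^{-1}.
\end{equation}
In particular $G_n$ and $L_n$ are martingales. With $R=(1-zWZ)^{-1}=1+GZ$ we have $G\tilde G^*=\omega R\tilde R^*$. Subtracting $\omega(R-1)(\tilde R-1)^*$ gives the Ward identity
\begin{equation}\label{ward}
G\big(\Pi+(1-\omega)(1-\Pi)\big)\tilde G^*=\omega\big(1+GZ+Z^*\tilde G^*\big).
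\end{equation}
Thus $S_n$ is a contraction on $\mathbb C^{B_n}$, it is unitary if $|z|=1$, and $\sum_{j\in B_n}|G_{ij}|^2\le1+2|G_{ii}|$ for all $i\in[N]$. Replacing $W$ by $W^T$ transposes $G$, so statements on rows also hold for columns.

Let $J_n$ be the orthogonal projection on the indicator vector of $B_n$.

\begin{lemma}\label{lem:matrix}
Let $T_n=S\circ\overline{S'}$, where $S=S_n(z)$ and $S'$ is $S_n(w)$ or $S_n(w)^T$. Let $P_n=\Pi_n$ for all $n$, or $P_n=\Pi_n-J_n$ for all $n$. Let $\Lambda\ge1$. On the event that the entries of $S$ and $S'$ are at most $(\Lambda/m)^{1/2}\le1/2$ at all times $m>n$,
\[
\|P_nT_nP_n\|\le\|P_NT_NP_N\|+\sum_{m>n}\frac{\|P_mT_m\|\,\|T_mP_m\|}m+\Op(\Lambda^2n^{-1/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{step}, $T_{m-1}=\Pi_{m-1}(T_m+\Delta_m)\Pi_{m-1}$, where
\[
\Delta_m=\xi\diag(S_{\cdot k})\,\overline{S'}\diag(S_{k\cdot})+\overline{\tilde\xi}\diag(\overline{S'_{\cdot k}})\,S\diag(\overline{S'_{k\cdot}})+\xi\overline{\tilde\xi}\,T_{\cdot k}T_{k\cdot}.
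\]
Since $S,S'$ are contractions, $\|\Delta_m\|\le C\Lambda/m$. By \eqref{xi}, $\E_m\Delta_m=T_m^2/m+O(\Lambda^2/m^2)$ in norm. The projections satisfy $P_n\le P_m\le\Pi_m$ for $m\ge n$, so $P_nT_nP_n=P_n(T_N+\sum_{m>n}\Delta_m)P_n$. Apply \eqref{freedman} to $\sum(\Delta_m-\E_m\Delta_m)$.
\end{proof}

\subsection{The entries.}

\begin{theorem}\label{thm:local}
For any $\e>0$ and $n\ge N^\e$, we have $\sup_{|z|\le1}\max_{i,j\in[N]}|G_n(z)_{ij}|\prec n^{-1/2}$.
\end{theorem}

\begin{proof}
Fix $z\in\T$, put $\Lambda=N^{\min(\e,\fa)/10}$, and stop the first time $\max|G_{ij}|^2>\Lambda/n$. Before that time, every row and column of $(|G_{ij}|^2)$ has sum at most $2$ over $B_n$, and squared $\ell^2(B_n)$ norm at most $2\Lambda/n$.

\smallskip\noindent{\it First step: paths of length three.} The matrix $T_n=S\circ\overline S$ is doubly stochastic on $B_n$. By Lemma \ref{lem:matrix} with $P_n=\Pi_n-J_n$, the norms $q_n=\|T_n-J_n\|$ satisfy
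\[
q_n\le N^{-\fa}+\sum_{m>n}q_m^2/m+\Op(\Lambda^2n^{-1/2}).
\]
By downward induction, $q_n\le1/\Lambda$ w.o.p. Writing $T_n=J_n+(T_n-J_n)$, we get for all $i,j\in[N]$
\begin{equation}\label{three}
\sum_{a,b\in B_n}|G_{ia}G_{ab}G_{bj}|^2\le\frac4n+q_n\frac{2\Lambda}n\le\frac6n .
\end{equation}

\noindent{\it Second step: paths of length two.} Let $y_n=(G_{ia}G_{aj})_{a\in B_n}$. Then $y_{n-1}=\Pi_{n-1}(y_n+\Delta_n)$, where now
\[
\Delta_n(a)=\xi(G_{ik}G_{ka}G_{aj}+G_{ia}G_{ak}G_{kj})+\xi^2G_{ik}G_{ka}G_{ak}G_{kj}.
\]
We have $\E_n\Delta_n=0$ and $\|\Delta_n\|\le C\Lambda/n$. By \eqref{three}, $\E_n\|\Delta_n\|^2\le Cn^{-2}+C\Lambda^3n^{-3}\le Cn^{-2}$. Since $\|y_N\|\le K_NN^{-1/2}$, \eqref{freedman} gives $\|y_n\|\prec n^{-1/2}$.

\smallskip\noindent{\it Third step: the entries.} The increment of $G_{ij}$ is at most $2\Lambda/n$ and has conditional variance at most $4\|y_n\|^2/n\prec n^{-2}$. Hence $G_{ij}\prec n^{-1/2}$ up to and including the stopping time. So w.o.p.\ the process is not stopped while $n\ge N^\e$.

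The identity $G(z)-G(w)=(w^{-1}-z^{-1})G(z)W^*G(w)$ extends the bound from an $N^{-10}$-net to all of $\T$. The maximum principle extends it to the disc.
\end{proof}

\begin{corollary}\label{cor:rig}
We have $\sup_{|z|<1}|\im L_U(z)|\prec1$ and $\theta_j-2\pi j/N\prec N^{-1}$. The vectors $\psi_a$ of an orthonormal eigenbasis of $U$ satisfy $\|\psi_a\|_\infty\prec N^{-1/2}$.
\end{corollary}

\begin{proof}
Let $n=\lceil N^\e\rceil$ with $\e$ arbitrarily small. By \eqref{step}, Theorem \ref{thm:local} and \eqref{freedman}, $\sup_{|z|\le1}|L_n|\prec1$. Each of the last $n$ steps changes the imaginary part by at most $\pi/2$. This proves the first claim. The second follows from
\begin{equation}\label{counting}
\im L_U(e^{-i\alpha})=\pi\,\#\{j:\theta_j<\alpha\}-\frac{N\alpha}2+\frac12\sum_j(\theta_j-\pi),\qquad\alpha\in(0,2\pi)\setminus\{\theta_j\}.
\end{equation}
If $zU\psi=\psi$, then $D^{-1}\psi=zW(Z_nD^{-1}\psi+\Pi_n\psi)$, that is,
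\begin{equation}\label{evec}
D^{-1}\psi=G_n(z)\Pi_n\psi .
\end{equation}
So $\|\psi\|_\infty^2\le2\|\Pi_n\psi\|^2$ on the event of Theorem \ref{thm:local}. W.o.p.\ this event has conditional probability at least $1/2$ given $D$. As $\E[\|\Pi_n\psi_a\|^2\,|\,D]=n/N$, we get $\|\psi_a\|_\infty^2\le4n/N$.
\end{proof}

\section{Mesoscopic Fluctuations}\label{sec:meso}

\subsection{The bracket.}
In this subsection $\e>0$ is arbitrary, $n\ge N^\e$, $|z|,|w|\le1$, and $c=\min(\fa,\e/4)$. Set
\[
T=S\circ\overline{\tilde S},\qquad \widehat T=S\circ\tilde S^*,\qquad H=S\circ S^T,\qquad x=\frac nN,\qquad\tau_n=\frac{x\omega}{1-(1-x)\omega}.
\]
Note that $|\tau_n|\le1$, and that the three matrices have Hilbert--Schmidt norm $\Op(1)$.

\begin{lemma}\label{lem:rows}
For all $i\in[N]$, $\ \sum_{j\in B_n}G_{ij}\overline{\tilde G_{ij}}=\tau_n+\Op(n^{-1/4})$.
\end{lemma}

\begin{proof}
Write $t_n(j)=G_{ij}\overline{\tilde G_{ij}}\prec1/n$, and let $y$ be its average over $B_n$. Let $n'=n-\lceil\sqrt n\rceil$ and $I=B_n\setminus B_{n'}$. By \eqref{step} and \eqref{freedman}, the entries of $G_{n'}-G_n$ are $\Op(n^{-3/4})$, so $t_{n'}-t_n\prec n^{-5/4}$.

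Given $(D,B_n)$, which determines $t_n$, the set $I$ is a uniform subset of $B_n$. Given $(D,B_{n'})$, which determines $t_{n'}$, it is a uniform subset of $[N]\setminus B_{n'}$. Applying Hoeffding's inequality twice, the average of $t_{n'}$ over $[N]\setminus B_{n'}$ is $y+\Op(n^{-5/4})$. The same clearly holds for its average over $B_{n'}$.

Put $q=n'+(N-n')(1-\omega)$. Since $\re(1-\omega)\ge0$, we have $n'+(N-n')|1-\omega|\le\sqrt2|q|$. So the $(i,i)$ entry of \eqref{ward} at time $n'$ reads $qy=\omega+\Op(n^{-1/2}+|q|n^{-5/4})$. Finally $\omega/q=\tau_n/n+O(n^{-3/2})$.
\end{proof}

\begin{lemma}\label{lem:norms}
We have $\|T-\tau_nJ_n\|+\|\widehat T-\mathbf 1_{\beta=1}\tau_nJ_n\|+\|H\|\prec N^{-c}$.
\end{lemma}

\begin{proof}
Let $P_n=\Pi_n-J_n$ and $q_n=\|T-\tau_nJ_n\|$. Lemma \ref{lem:rows} for rows and columns gives $q_n\le\|P_nTP_n\|+\Op(n^{-1/4})$. Also $\|P_nT\|,\|TP_n\|\le q_n$. By Lemma \ref{lem:matrix},
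\[
q_n\le\sum_{m>n}q_m^2/m+\Op(N^{-c}),
\]
and induction gives $q_n\prec N^{-c}$. For $\beta=1$, $\widehat T=T$. For $\beta=2$, the same induction applies to $\|\widehat T\|$, with $P_n=\Pi_n$ and (A3).

Finally, $H_{n-1}=\Pi_{n-1}(H+\xi H^{(1)}+\xi^2H^{(2)})\Pi_{n-1}$, where
\begin{equation}\label{H}
H^{(1)}_{ij}=S_{ik}S_{kj}S_{ji}+S_{jk}S_{ki}S_{ij},\qquad H^{(2)}_{ij}=H_{ik}H_{kj}.
\end{equation}
Both matrices have norm $\Op(1/n)$, and $\E_\zeta\xi=\E_\zeta\xi^2=0$. So (A2) and \eqref{freedman} bound $\|H\|$.
\end{proof}

In the rest of this section $(v_1,v_2)=v(W)$, and $v_p=2/\beta$ for $p\ge3$.

\begin{lemma}\label{lem:trace}
We have $\tr T=x\sum_{p\ge1}v_p(1-x)^{p-1}\omega^p+\Op(N^{-c})$.
\end{lemma}

\begin{proof}
Since $|\tr Q^3|\le\|Q\|\|Q\|_\HS^2$, Lemma \ref{lem:norms} gives $\tr T^3+\tr\widehat T^3=\frac2\beta\tau_n^3+\Op(N^{-c})$. We expand $\tr T=\sum_iS_{ii}\overline{\tilde S_{ii}}$ with \eqref{step}, and $\tr T^2=\sum_{i,j}H_{ij}\overline{\tilde H_{ij}}$ with \eqref{H}. We use \eqref{xi} and the identity
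\[
\sum_{k,i,j}H^{(1)}_{ij}\overline{\tilde H^{(1)}_{ij}}=2\tr T^3+2\tr\widehat T^3.
\]
Taking into account the deletion of the index $k$, we find
\begin{align*}
\E_n\tr T_{n-1}&=(1-\tfrac1n)\tr T+\tfrac1n\tr T^2+\Op(n^{-3/2}),\\
\E_n\tr T^2_{n-1}&=(1-\tfrac2n)\tr T^2+\tfrac4{\beta n}\tau_n^3+\Op(N^{-c}/n).
\end{align*}
All terms in the two increments are $\Op(1/n)$, except for
\[
\xi\sum_iH_{ki}\overline{\tilde S_{ii}},\qquad 2\xi(SKS)_{kk}\quad\text{with }K=S\circ\overline{\tilde H},
\]
and their analogues with $\overline{\tilde\xi}$. These are $\Op(n^{-1/2})$. Summed over $k$, their squared moduli are $\Op(\|H\|^2)$ and $O(\|K\|_\HS^2)=\Op(1/n)$ respectively. So both increments have conditional variance $\Op(N^{-2c}/n)$.

Now let
\[
\mathsf a_1=\tfrac2\beta\tau+(v_1-\tfrac2\beta)x\omega+(v_2-\tfrac2\beta)x(1-x)\omega^2,\qquad \mathsf a_2=\tfrac2\beta\tau^2+(v_2-\tfrac2\beta)x^2\omega^2 .
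\]
The first is the series in the statement. At $x=1$ they equal $\tr T_N$ and $\tr T_N^2$. From $x\partial_x\tau=\tau-\tau^2$ we get $-x\partial_x\mathsf a_1=\mathsf a_2-\mathsf a_1$ and $-x\partial_x\mathsf a_2=\frac4\beta\tau^3-2\mathsf a_2$. So they obey the two recursions above up to $\Op(n^{-2})$. The factors $1-\frac1n$ and $1-\frac2n$ are deterministic and lie in $[0,1]$. Summing the recursions and applying \eqref{freedman} gives first $\tr T^2-\mathsf a_2\prec N^{-c}$, and then $\tr T-\mathsf a_1\prec N^{-c}$.
\end{proof}

\subsection{Gaussian replacement.}
From here to the end of Section \ref{sec:proof} we fix
\begin{equation}\label{param}
\e=\fa/4,\qquad t=N^{-1+\e},\qquad\delta=\e/100,\qquad\rho=1-N^{-1-\delta},\qquad n_0=\lceil N^{\e/8}\rceil.
\end{equation}

\begin{lemma}\label{lem:rest}
We have $\sup_{|z|=e^{-t/2}}|L_U(z)-L_{n_0}(z)|\prec N^{-\e/8}$.
\end{lemma}

\begin{proof}
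At time $\lceil N^{\e/2}\rceil$ the entries of $G$ are $\Op(N^{-\e/4})$. From that time on, stop when an entry exceeds $b=N^{\e'-\e/4}$, where $0<\e'<\e/8$. For $n\ge n_0$, Lemma \ref{lem:rows} with $w=z$ gives $\sum_{j\in B_n}|G_{ij}|^2\prec n^{-1/4}$, because $\tau_n\le2nN^{-\e}$. So the increments of $G_{ij}$ are at most $2b^2$ and have conditional variance $\Op(b^2n^{-5/4})$. Down to time $n_0$, the total change of $G_{ij}$ is $\Op(bn_0^{-1/8}+b^2)$. Afterwards it is at most $2n_0b^2$. Hence w.o.p.\ we never stop, and \eqref{step} gives $|L_0-L_{n_0}|\le2n_0b$.
\end{proof}

We call a real $C^3$ functional $\Phi$ on $C(\T,\mathbb C)$ \emph{regular} if it is bounded and the following holds for $j\le3$. Its $j$-th derivative integrates the real and imaginary parts of its $j$ arguments against signed measures on $\T^j$ of total variation at most $(\log N)^C$. Define
\[
\mathcal G(z)=\sum_{p\ge1}\sqrt{v_pc_p}\,g_pz^p,\qquad c_p=\frac1N\sum_{n_0<n\le N}\Big(1-\frac nN\Big)^{p-1}.
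\]
For fixed $p$ we have $c_p\to1/p$.

\begin{proposition}\label{prop:gauss}
Uniformly over regular $\Phi$ with given bounds, $\E\Phi(L_U(e^{-t/2}\cdot))=\E\Phi(\mathcal G(e^{-t/2}\cdot))+o(1)$.
\end{proposition}

\begin{proof}
All functions are restricted to $|z|=e^{-t/2}$. By Lemma \ref{lem:rest} we may replace $L_U$ by $L_{n_0}=\sum_{n>n_0}X_n$, where $X_n=\log(1-\zeta_kG_{kk})$. We have $\sup|X_n|\prec n^{-1/2}$ and $\E_nX_n(z)=\E_nX_n(z)X_n(w)=0$. By Lemma \ref{lem:trace}, for some $c>0$,
\[
\E_nX_n(z)\overline{X_n(w)}=\frac{\tr T}n+\Op(n^{-2})=\frac1N\sum_{p\ge1}v_p\Big(1-\frac nN\Big)^{p-1}(z\bar w)^p+\Op(N^{-c}/n).
\]
Let $\mathcal G_n$ be independent Gaussian power series whose covariance is the last sum. Then $\sup|\mathcal G_n|\prec n^{-1/2}$, and $\sum_{n>n_0}\mathcal G_n$ has the law of $\mathcal G$.

Put $h_n=L_n+\sum_{n_0<m<n}\mathcal G_m$. The difference we need to bound is $\sum_{n>n_0}\E[\Phi(h_n+X_n)-\Phi(h_n+\mathcal G_n)]$. Expand around $h_n$, and condition on $\mathcal F_n$ and $(\mathcal G_m)_{m<n}$. The first order terms vanish, so the $n$-th summand is at most $N^{o(1)}(N^{-c}/n+n^{-3/2})$. The sum is $o(1)$.
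\end{proof}

\section{Relaxation}\label{sec:relax}

Circular Dyson Brownian motion is the system
\begin{equation}\label{dbm}
dx_j=\sqrt{\frac2{\beta N}}\,db_j+\frac1{2N}\sum_{k\ne j}\cot\frac{x_j-x_k}2\,ds,\qquad x_1\le\dots\le x_N\le x_1+2\pi,
\end{equation}
with independent Brownian motions $b_j$. It has a unique strong solution, with no collisions at positive times \cite{CepLep}, and it preserves the C$\beta$E.

Let $\lambda(s)$ be the solution started from the eigenangles of $U$. Let $\mu(s)$ be the solution with the same $b_j$, started from the eigenangles of an independent $\mathsf C$. For a configuration $x$ write $L^x(z)=\sum_j\log(1-ze^{ix_j})$.

\begin{proposition}\label{prop:relax}
There is a random $2\pi$-periodic $C^1$ function $\ell$, with $\|\ell\|_\infty\prec N^{-1}$ and $\|\ell'\|_\infty\prec N^{-\e}$, such that
\[
\sup_\alpha\Big|L^{\lambda(t)}(\rho e^{-i(\alpha+\ell(\alpha))})-L^{\mu(t)}(\rho e^{-i\alpha})-(L_U-L_{\mathsf C})(e^{-t/2-i\alpha})\Big|\prec N^{-\delta}.
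\]
\end{proposition}

\subsection{Local averages.}
For $\nu\in[0,1)$, let $x=x^\nu$ solve \eqref{dbm} from $\nu\lambda(0)+(1-\nu)\mu(0)$, and let $u=\partial_\nu x$. Then $\lambda-\mu=\int_0^1u\,d\nu$ and
\begin{equation}\label{parabolic}
\dot u_j=\sum_{k\ne j}c_{jk}(u_k-u_j),\qquad c_{jk}=\frac1{4N\sin^2((x_j-x_k)/2)} .
\end{equation}
So $\sum u_j$ is constant and $\max|u_j|$ is nonincreasing.

Corollary \ref{cor:rig} applies to $\lambda(0)$. It also applies to $\mu(s)$ up to a cyclic shift of the labels. This shift is $\Op(1)$, because $\sum\mu_j$ is a Brownian motion with variance $2s/\beta$. Therefore, for $s\le t$,
\begin{equation}\label{rigdyn}
u_j(s)\prec N^{-1},\qquad x_j(s)-2\pi j/N\prec N^{-1}.
\end{equation}

For $\eta=1-|z|\ge1/N$ put
\[
h_j=\frac{ze^{ix_j}}{1-ze^{ix_j}},\qquad\Sigma=\sum_jh_j,\qquad f_s(z)=\partial_\nu L^{x(s)}(z)=-i\sum_ju_jh_j .
\]
By \eqref{rigdyn}, $\sum_j|1+h_j|^p\prec N\eta^{1-p}$ for $p\ge1$, and hence $\partial_z^pf\prec\eta^{-p}$ for $p\ge0$. Comparing with equally spaced points, for which $\Sigma=Nz^N/(1-z^N)$, we also get $\Sigma\prec1/\eta$.

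Let $\mathcal A$ be the generator of \eqref{dbm}. Symmetrizing the drift in $j,k$ gives
\begin{equation}\label{AL}
\mathcal AL^x=\frac\Sigma2\Big(1+\frac\Sigma N\Big)+\Big(\frac1\beta-\frac12\Big)\frac1N\sum_jh_j(1+h_j).
\end{equation}
Here $\Sigma=-z\partial_zL^x$ and $\sum h_j(1+h_j)=-(z\partial_z)^2L^x$. Differentiating It\^o's formula for $L^x$ in $\nu$, we obtain
\[
df=-\Big(\frac12+\frac\Sigma N\Big)z\partial_zf\,ds-\Big(\frac1\beta-\frac12\Big)\frac{(z\partial_z)^2f}N\,ds+\sqrt{\frac2{\beta N}}\sum_ju_jh_j(1+h_j)\,db_j .
\]
The drift is $-\frac12z\partial_zf+\Op(N^{-1}\eta^{-2})$, and the bracket grows at rate $\Op(N^{-2}\eta^{-3})$. Integrating along the path $s'\mapsto e^{-(s-s')/2}z$ yields
\begin{equation}\label{advect}
f_s(z)=f_0(e^{-s/2}z)+\Op\Big(\frac1{N\eta}\Big),\qquad s\le t.
\end{equation}

Let $\mathsf P(y)=\re\frac{1+y}{1-y}$ be the Poisson kernel, and set
\[
\bar u_s(z)=\frac1N\sum_ju_j\mathsf P(ze^{ix_j})=\frac1N\Big(\sum_ju_j-2\im f_s(z)\Big).
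\]
We define $\ell^\nu(\alpha)=\bar u_0(e^{-t/2-i\alpha})$ and $\ell=\int_0^1\ell^\nu d\nu$. On $|z|\le e^{-t/4}$ we have $\bar u_0\prec1/N$ and $\nabla\bar u_0\prec1/(Nt)$. This gives the bounds on $\ell$ and $\ell'$.

\subsection{The eigenvalues.}
Set $R=N^{-1+\e/3}$. Distances are taken modulo $2\pi$.

\begin{lemma}\label{lem:holder}
If $\dist(2\pi j/N,\alpha)\le R$, then $\lambda_j(t)-\mu_j(t)-\ell(\alpha)\prec N^{-1-\e/48}$.
\end{lemma}

\begin{proof}
Fix $\nu$ and $\alpha$. The vector $w_j=u_j-\ell^\nu(\alpha)$ solves \eqref{parabolic}. It suffices to prove $\mathcal E(t)\prec N^{-2-\e/24}$, where
\[
\mathcal E=\sum_j\Psi(x_j)w_j^2,\qquad\Psi(y)=\frac{R^2}{R^2+|e^{iy}-e^{i\alpha}|^2}.
\]
By It\^o's formula and the symmetry of $c_{jk}$, the drift of $\mathcal E$ is
\begin{equation}\label{drift}
\sum_jw_j^2\Big(\frac{\Psi''(x_j)}{\beta N}+\sum_{k\ne j}c_{jk}\big[\Psi(x_k)-\Psi(x_j)-\Psi'(x_j)\sin(x_k-x_j)\big]\Big)-\sum_j\Psi(x_j)\sum_{k\ne j}c_{jk}(w_k-w_j)^2 .
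\end{equation}

We claim that the large parenthesis is $\Op(\Psi(x_j)/R)$. We have $|\Psi^{(p)}|\le C\Psi/R^p$, which handles $\Psi''$. The $\Op(NR)$ terms with $\dist(x_k,x_j)\le R$ are each $O(\Psi(x_j)/(NR^2))$, by Taylor's formula. For the other $k$ we bound the three terms in the bracket separately, using \eqref{rigdyn}. The only sum that is not immediate is $\sum c_{jk}\Psi(x_k)$. It is at most $CR^{-2}$ times a Riemann sum for the convolution of two Cauchy profiles of height $1$ and width $R$, so it is $\Op(\Psi(x_j)/R)$. This proves the claim.

For the last term in \eqref{drift}, take $\eta=N^{-1+\e/4}$ and $p_{jk}=\frac1N\mathsf P((1-\eta)e^{i(x_k-x_j)})$. Then $c_{jk}\ge p_{jk}/(4\eta)$, and $\sum_kp_{jk}=1+\Op(1/(N\eta))$ by the bound on $\Sigma$. Let $\bar w_j$ be the average of $w$ with weights proportional to $p_{jk}$. By Jensen's inequality, w.o.p.
\[
\sum_kc_{jk}(w_k-w_j)^2\ge\frac{(w_j-\bar w_j)^2}{5\eta}\ge\frac{w_j^2}{10\eta}-\frac{\bar w_j^2}{5\eta}.
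\]
For $s\in[t-R,t]$, \eqref{advect} and the bounds on $\bar u_0$ give
\[
N\bar w_j\prec\frac1{N\eta}+\min\Big(1,\frac{R+\dist(x_j,\alpha)}t\Big).
\]
It follows that
\[
\sum_j\Psi(x_j)\bar w_j^2\prec\frac RN\Big(\frac1{(N\eta)^2}+\frac Rt\Big)\prec N^{-2-\e/6}.
\]
Since $\eta/R=N^{-\e/12}$, the drift on $[t-R,t]$ is at most $-\mathcal E/(20\eta)+\Op(N^{-2-\e/6}/\eta)$. The bracket of $\mathcal E$ grows at rate $\frac2{\beta N}\sum\Psi'(x_j)^2w_j^4\prec N^{-4}/R$. Duhamel's formula gives $\mathcal E(t)\prec N^{-2-\e/6}+N^{-2}\sqrt{\eta/R}$, as required.
\end{proof}

\subsection{The characteristic polynomial.}

\begin{proof}[Proof of Proposition \ref{prop:relax}]
Let $\eta=N^{-1+\e/6}$, $r=1-\eta$, and write $\ell=\ell(\alpha)$. Integrate \eqref{advect} over $\nu$ at $z=re^{-i\alpha}$. By the bound on $\Sigma$, rotating the argument of $L^{\lambda(t)}$ by $\ell$ costs $\Op(1/(N\eta))$, and replacing $re^{-t/2}$ by $e^{-t/2}$ costs $\Op(\eta/t)$. This proves the proposition with $r$ in place of $\rho$, with error $\Op(N^{-\e/6})$.

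It remains to bound
\[
\sum_j\big[g(\lambda_j(t)-\ell-\alpha)-g(\mu_j(t)-\alpha)\big],\qquad g(y)=\log\frac{1-\rho e^{iy}}{1-re^{iy}}.
\]
We have $|g'(y)|\le\eta\,|1-\rho e^{iy}|^{-1}|1-re^{iy}|^{-1}$. By Lemma \ref{lem:holder} and \eqref{rigdyn}, the indices with $\dist(2\pi j/N,\alpha)\le R$ contribute $\Op(N^{-1-\e/48}N^{1+\delta})$. By \eqref{rigdyn}, the others contribute $\Op(\eta/R)$. Both are $\Op(N^{-\delta})$.
\end{proof}

\section{Short-Time Invariance}\label{sec:short}

Let $(\psi_a)$ be an orthonormal eigenbasis of $U$, chosen as a function of $D$. For $\beta=1$ we take $D^{-1/2}\psi_a$ real, which is possible because $D^{1/2}WD^{1/2}$ is symmetric and unitary. The following estimate is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:overlap}
The overlaps $O_{ab}=\sum_j|\psi_a(j)|^2|\psi_b(j)|^2$ satisfy $NO_{ab}=1+\frac2\beta\delta_{ab}+\Op(N^{-\fa})$.
\end{proposition}

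\begin{proposition}\label{prop:short}
Uniformly over regular $\Phi$ with given bounds, $\E\Phi(L^{\lambda(t)}(\rho\,\cdot))=\E\Phi(L_U(\rho\,\cdot))+o(1)$.
\end{proposition}

\begin{proof}
{\it First step: the generators.} We regard $\Phi$ as a smooth function of the eigenangles, or of the phases. Let $\partial_j$ be the derivative in $\arg\zeta_j$, and $\partial=\sum_j\partial_j$. By periodicity, $\E\partial_j^2\Phi=\E\partial^2\Phi=0$. With $h_a$ as in Section \ref{sec:relax}, differentiating the resolvent $(1-zU)^{-1}$ gives
\[
\partial_jL_U=-i\sum_ah_a|\psi_a(j)|^2,\qquad\sum_j\partial_j^2L_U=\sum_{a,b}O_{ab}\,h_a(1+h_b).
\]
Also $\partial L_U=-i\Sigma$ and $\partial^2L_U=\sum h_a(1+h_a)$.

By the chain rule, $\sum_j\partial_j^2\Phi$ is linear in $(O_{ab})$. If $O_{ab}$ is replaced by $(1+\frac2\beta\delta_{ab})/N$, it becomes exactly $\frac1N\partial^2\Phi+2\mathcal A\Phi$. For the terms with one derivative of $\Phi$ this is \eqref{AL}. For the terms with two derivatives, the constant part gives $\frac1N\partial^2$ and the diagonal part gives the diffusion term of $2\mathcal A$.

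On $|z|=\rho$, Corollary \ref{cor:rig} gives $\sum_a(|h_a|+1)\prec N^{1+\delta}$. So the replacement costs $\Op(N^{1-\fa+2\delta})$, and
\begin{equation}\label{almost}
|\E\mathcal A\Phi|\le N^{1-\fa+2\delta+o(1)} .
\end{equation}

\noindent{\it Second step: the dynamics stays in the model.} Let $V_s$ be the unitary Brownian motion $dV=i\,d\mathsf H\,V-\frac\beta4V\,ds$ with $V_0=1$. Here $\mathsf H$ is a Hermitian Brownian motion, independent of $D$, with $\E|\mathsf H_{ij}(s)|^2=\beta s/(2N)$. Set $W_s=V_sW$ if $\beta=2$, and $W_s=V_sWV_s^T$ if $\beta=1$. The law of $V$ is invariant under conjugation by $D$ and by $D^{1/2}$. So $DW_s$ (for $\beta=2$) and $D^{1/2}W_sD^{1/2}$ (for $\beta=1$) are Dyson's matrix processes \cite{Dyson}, and the spectrum of $DW_s$ has the law of $\lambda(s)$.

Each entry of $W_s$ has bounded drift and a bracket growing at rate $O(1/N)$. Hence the entries of $W_s-W$ are $\Op(N^{-1+\e})$ for $s\le t$, and the norms in Definition \ref{def} change by $\Op(N^{-1/2+\e})$. So w.o.p.\ $W_s$ is admissible with parameters $\fa/2$ and $2K_N$. We apply \eqref{almost} conditionally on $W_s$ and integrate over $s\le t$. The total error is at most $N^{\e-\fa/2+2\delta+o(1)}=o(1)$.
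\end{proof}

\section{Maximum for Matrices with Random Phases}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:comp}.}
Observables are $1$-Lipschitz for the supremum norm. So we may assume that each $f$ is a trigonometric polynomial, and that $\chi$ has three bounded derivatives.

Let $\mathbf F_N$ be $\mathbf F$ with each $\gamma=\infty$ replaced by $(\log N)^2$. The $j$-th derivative of \eqref{obs} is $\gamma^{j-1}$ times a joint cumulant for a probability measure on $\T$. Hence $h\mapsto\chi(\mathbf F_N(h+h_0)-m)$ is regular, uniformly in $m$ and in the continuous function $h_0$.

\smallskip\noindent{\it First step: regularization.} We show that w.o.p.
\begin{equation}\label{reg}
\mathbf F(L_U)=\mathbf F_N(L_U(\rho\,\cdot))+o(1).
\end{equation}
Let $X_r(\alpha)=\re(\sigma L_U(re^{-i\alpha}))$. Then $X_\rho$ is a Poisson average of $X_1$, and the same averaging changes $f$ by $o(1)$. By Jensen's inequality, $F(L_U(\rho\,\cdot))\le F(L_U)+o(1)$.

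For the converse with $\sigma=1$, the inequality $|1-\rho e^{iy}|^2\ge\rho|1-e^{iy}|^2$ gives $X_\rho\ge X_1-N^{-\delta}$. For $\sigma=\pm i$, \eqref{counting} gives $X_1(\alpha+y)\ge X_1(\alpha)-N|y|/2$ for all $y$ of one fixed sign. Take $y$ of that sign with $|y|=N^{-1-\delta/2}$. The Poisson kernel centered at $\alpha+y$ has mass $O(N^{-\delta/2})$ outside the interval between $\alpha$ and $\alpha+2y$, and $\|X_1\|_\infty\prec1$. So $X_\rho(\alpha+y)\ge X_1(\alpha)-o(1)$. In both cases the converse inequality follows.

Finally, $X_\rho+f$ is $N^3$-Lipschitz, so replacing $\gamma=\infty$ by $(\log N)^2$ costs $O(1/\log N)$. This proves \eqref{reg}.

\smallskip\noindent{\it Second step: a universal representation.} By Proposition \ref{prop:short}, we may replace $L_U(\rho\,\cdot)$ by $L^{\lambda(t)}(\rho\,\cdot)$ inside the expectation. W.o.p.\ the map $\alpha\mapsto\alpha+\ell(\alpha)$ is a diffeomorphism of the circle which is $C^1$-close to the identity. So Proposition \ref{prop:relax} gives, w.o.p.,
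\[
\mathbf F_N(L^{\lambda(t)}(\rho\,\cdot))=\mathbf F_N\big(h_0+L_U(e^{-t/2}\cdot)\big)+o(1),\qquad h_0(z)=L^{\mu(t)}(\rho z)-L^{\mu(0)}(e^{-t/2}z).
\]
The field $h_0$ is independent of $U$. Conditionally on it, Proposition \ref{prop:gauss} replaces $L_U$ by $\mathcal G$. The first two modes of $\mathcal G(e^{-t/2}\cdot)$ converge to $Y_v$. Let $\Xi$ be the sum of $h_0$ and the other modes. We have shown that, uniformly in $m$,
\begin{equation}\label{master}
\E\chi(\mathbf F(L_U)-m)=\E\chi(\mathbf F_N(\Xi+Y_v)-m)+o(1),
\end{equation}
where $\Xi$ is independent of $Y_v$ and its law depends only on $N$, $\beta$ and $\fa$.

By Lemma \ref{lem:cbe}, \eqref{master} also holds for $\mathsf C$, with $v^\beta$ in place of $v$. Condition on $Y_{v'}$, respectively $Y_{v''}$, and absorb it into the functions $f$. By dominated convergence, both expectations in the theorem equal $\E\chi(\mathbf F_N(\Xi+Y_{v+v'})-m)+o(1)$, uniformly in $m$. \qed

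\subsection{Proof of Theorem \ref{thm:max}.}
Part (i) follows from Theorem \ref{thm:comp} with $v'=v''=0$ and Theorem \ref{thm:known}(b).

For (ii), let $F=\max\re$ and let $\chi$ be as above. For $y\in\mathbb C^2$ put $p_y(z)=y_1z+y_2z^2$ and
\[
\mathcal I_N(y)=\E\chi(F_N(\Xi+p_y)-m_N).
\]
Let $\mathcal I(y)$ be the integral of $\chi$ against the law with distribution function
\[
x\mapsto\E\exp\Big(-A_\beta e^{-\sqrt{2\beta}x}\int e^{\sqrt{2\beta}\re p_y}d\mathscr M\Big).
\]
Let $\mathsf g$ be the Gaussian density of the coefficients of $Y_{v^\beta}$. Apply \eqref{tilted} and \eqref{master} to $\mathsf C$ with $f=\re p_y$. This shows that $\mathcal I_N*\mathsf g\to\mathcal I*\mathsf g$ pointwise.

The $\mathcal I_N$ are uniformly bounded and uniformly Lipschitz, and convolution with $\mathsf g$ is injective on bounded continuous functions. By the Arzel\`a--Ascoli theorem, $\mathcal I_N\to\mathcal I$ pointwise. Integrating over the coefficients of $Y_v$ and using \eqref{master} for $U$ gives (ii). \qed

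\subsection{Rigidity and multiplicative chaos.}
By \eqref{counting}, the one-sided limits of $\im L_U(e^{-i\alpha})$ at a simple eigenangle $\theta_j$ are $\frac N2(\bar\theta_j-\theta_j)\pm\frac\pi2$. At a multiple eigenangle the same holds with the last and the first index. Therefore
\[
\frac N2\max_j|\theta_j-\bar\theta_j|+\frac\pi2=\max\Big(\sup_\T\im L_U,\ \sup_\T(-\im L_U)\Big).
\]
Tightness in Theorem \ref{thm:rig} follows from Theorem \ref{thm:known}(a) and Theorem \ref{thm:comp} with $v'=v^\beta$ and $v''=v$. Its second claim follows with $v'=v''=0$.

The integral of $e^{\gamma f}$ against the measure in Corollary \ref{cor:gmc} is $e^{\gamma(F(L_U)-m)}$ for a deterministic $m$. Strictly positive continuous test functions determine convergence in law of random measures on $\T$. So Corollary \ref{cor:gmc} follows from Theorems \ref{thm:comp} and \ref{thm:known}(c). \qed

\subsection{Proof of Corollary \ref{cor:graph}.}
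By the Kronecker--Weyl theorem, $e^{iEl}$ converges in law to $D$ as $T\to\infty$. It remains to compare the maxima over $h\in[0,2\pi]$ of $\log|\det(1-U_h)|$ and $\log|\det(1-U_h')|$, where $U_h=e^{ih}U$ and $U'_h=e^{ihl}U$. Note that $\|U_h-U_h'\|\le2\pi N^{-3}$.

With $r=1-N^{-3/2}$ we have
\[
\log|\det(1-U'_h)|\le\log|\det(1-rU'_h)|+O(N^{-1/2})\le\log|\det(1-rU_h)|+O(N^{-1/2}).
\]
The right side is at most $\max_\T\re L_U+o(1)$. Conversely, let $h$ maximize $|\det(1-U_h)|$. By Bernstein's inequality, $e^{ih}$ is at distance at least $1/N$ from the zeros of $\det(1-zU)$. So $\|(1-U_h)^{-1}\|\le N$, and the two log-determinants differ by $O(1/N)$ at this $h$. \qed

\appendix
\section{Fourth Moments of Eigenvectors}\label{app}

This appendix proves Proposition \ref{prop:overlap}, using only Section \ref{sec:local}. Here $\e>0$ is again arbitrarily small.

\subsection{The cumulant tensors.}
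Let $n_1=N-\lceil\sqrt N\rceil$, let $A=[N]\setminus B_{n_1}$, and write $\langle\cdot\rangle$ for the average over $A$. Define a $4$-linear form on $\mathbb C^A$ by
\[
\kappa(f_1,f_2,f_3,f_4)=\langle f_1f_2f_3f_4\rangle-\langle f_1f_3\rangle\langle f_2f_4\rangle-\langle f_1f_4\rangle\langle f_2f_3\rangle-\mathbf 1_{\beta=1}\langle f_1f_2\rangle\langle f_3f_4\rangle .
\]
Let $n\le n_1$ and $z\in\T$. A \emph{positive leg} is a family $(\phi_a)_{a\in[N]}$ of vectors
\[
\phi_a(j)=\zeta_j^{1/2}G^\phi_{ja},\qquad j\in A,
\]
where $G^\phi$ is $G_n(z)$ or $G_n(z)^T$. We set $\xi^\phi=\xi$. A \emph{negative leg} is the complex conjugate of a positive one, with $G^\phi$ and $\xi^\phi$ conjugated too. The \emph{flip} $\hat\phi$ of a leg is obtained by transposing $G^\phi$ and conjugating. By \eqref{step}, and by \eqref{ward} with $w=z$ and row index in $A$,
\begin{equation}\label{legs}
\phi_a\ \text{becomes}\ \phi_a+\xi^\phi G^\phi_{ka}\phi_k\ \text{in one step},\qquad\hat\phi_b=\sum_{a\in B_n}\overline{G^\phi_{ba}}\,\phi_a\quad(b\in B_n).
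\end{equation}

Fix $z,w\in\T$. Let $\phi^1,\phi^2$ be the positive legs built on $G_n(z)$ and $G_n(w)$, and let $\phi^3,\phi^4$ be their conjugates. Flipping any subset of the four legs gives sixteen tensors
\[
X(a_1,a_2,a_3,a_4)=\kappa(\phi^1_{a_1},\phi^2_{a_2},\phi^3_{a_3},\phi^4_{a_4}).
\]
Let $\Gamma_n=n^2\max|X|$, the maximum being over these tensors and all indices in $[N]$. Theorem \ref{thm:local} gives $\Gamma_n\prec1$. We improve this as follows.

\begin{lemma}\label{lem:tensor}
For $N^\e\le n\le n_1$, we have $\Gamma_n^2\prec N^{-2\fa}+n/N$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:overlap}]
Take $n=\lceil N^\e\rceil$. Lemma \ref{lem:tensor} holds for all $z,w\in\T$ at once, so we may choose $z=e^{-i\theta_a}$ and $w=e^{-i\theta_b}$. Let $f=D^{-1/2}\psi_a$ and $g=D^{-1/2}\psi_b$. By \eqref{evec}, $f=\sum_{i\in B_n}\psi_a(i)\phi^1_i$ on $A$, and likewise for $g$. By Corollary \ref{cor:rig},
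\[
N^2\kappa(f,g,\bar f,\bar g)\prec n^2\Gamma_n\prec N^{2\e-\fa}.
\]
The set $A$ is independent of $D$. By Hoeffding's inequality we may replace the averages over $A$ by averages over $[N]$, at cost $\Op(N^{-1/4})$. The left side becomes $NO_{ab}-1-\delta_{ab}-\mathbf 1_{\beta=1}\delta_{ab}$. Since $\e$ is arbitrary, the claim follows.
\end{proof}

We prove Lemma \ref{lem:tensor} through partial averages of $|X|^2$. Fix one of the sixteen tensors. A \emph{pattern} $\pi$ is a collection of disjoint blocks in $\{1,2,3,4\}$. Each block is either a singleton or a pair of legs of opposite signs. The remaining legs are \emph{fixed}, at given indices in $[N]$. Give each block one index in $B_n$, common to its legs, and let $V_n^\pi$ be $n^4$ times the average of $|X|^2$ over these indices.

Let $V_n^+$ be the maximum of $V_n^{\pi'}$ over the patterns $\pi'$ that have one more block than $\pi$ and whose fixed legs are among those of $\pi$, at the same indices. If there is no such pattern, $V_n^+=0$.

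\subsection{Initial condition.}

\begin{lemma}\label{lem:init}
If $\pi$ has no fixed leg, then $V^\pi_{n_1}\prec N^{-2\fa}$.
\end{lemma}

\begin{proof}
By \eqref{step} and \eqref{freedman}, the entries of $G_{n_1}-zW$ are $\Op(N^{-3/4})$. So $\phi_a^r(j)=\zeta_j^{\pm1/2}W^r_{ja}+\Op(N^{-3/4})$. Here $W^r$ is a unimodular multiple of $W$ or $W^T$ for a positive leg, and of $\overline W$ or $W^*$ for a negative leg.

For a set $I$ of two or four legs, put
\[
\mathsf m_I=N^{|I|/2-1}\sum_{j=1}^N\prod_{r\in I}W^r_{ja_r}
\]
if the signs in $I$ sum to zero, and $\mathsf m_I=0$ otherwise. Then $\mathsf m_I\prec1$. We apply Hoeffding's inequality, to the choice of $A$ in the first case and to the independent phases in the second. This gives
\[
N^2X=\mathsf m_{1234}-\mathsf m_{13}\mathsf m_{24}-\mathsf m_{14}\mathsf m_{23}-\mathbf 1_{\beta=1}\mathsf m_{12}\mathsf m_{34}+\Op(N^{-1/4}).
\]
Up to a constant factor, we may average $|X|^2$ over $[N]$ instead of $B_{n_1}$.

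Suppose that some leg $r\in I$ does not share its index with another leg of $I$. By unitarity of $W^r$, the average of $|\mathsf m_I|^2$ over $a_r$ is $\Op(1/N)$. This settles every pattern with a singleton.

If $\pi$ consists of pairs $\{r,s\}$ and $\{r',s'\}$, with indices $a$ and $b$, the same remark disposes of the other two pairings. With $K=W^r\circ W^s$ and $K'=W^{r'}\circ W^{s'}$, what is left is
\[
\mathsf m_{1234}-\mathsf m_{rs}\mathsf m_{r's'}=N\big(K^T(1-J)K'\big)_{ab}.
\]
Its mean square is at most $\|K\|_\HS^2\|(1-J)K'\|^2$. This is $\Op(N^{-2\fa})$, because $K'$ is $M$ or $W\circ W^*$ up to transposition and a unimodular factor.

There is one exception: if $\beta=2$ and the pairs are $\{1,2\}$ and $\{3,4\}$, nothing is subtracted. In that case legs $3$ and $4$ have opposite signs, so exactly one of them is flipped. Then $\|K'\|=\|W\circ W^*\|\le N^{-\fa}$, and the same bound holds.
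\end{proof}

\subsection{One step.}

\begin{lemma}\label{lem:one}
Suppose $\pi$ has $\mathsf f$ fixed legs, and write $V=V_n^\pi$. Then
\[
\E_nV_{n-1}^\pi\le\Big(1-\frac{\mathsf f}n\Big)V+\Op\Big(\frac{V^++\sqrt{VV^+}}n+\frac{\Gamma_n^2}{n^{3/2}}\Big).
\]
The increment $V^\pi_{n-1}-V$ is $\Op(\Gamma_n^2n^{-1/2})$ and has conditional variance $\Op(VV^+/n+\Gamma_n^4/n^2)$.
\end{lemma}

\begin{proof}
Let $\mathsf p$ be the number of pairs and $|\pi|$ the number of blocks. Then $V=n^{4-|\pi|}\sum|X|^2$ and $4-|\pi|=\mathsf p+\mathsf f$. We first keep the prefactor $n^{4-|\pi|}$ unchanged, and write $(\cdot,\cdot)$ for the inner product with this normalization.

We apply \eqref{legs} to the fixed and paired legs. This turns $X$ into $\sum_Iy_I$, the sum being over sets $I$ of such legs. Here $y_I$ is $\prod_{r\in I}\xi^rG^r_{ka_r}$ times the value of $X$ with $a_r$ replaced by $k$ for $r\in I$.

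For the singletons we use unitarity of $S_n$. For $f\in\mathbb C^{B_n}$ and $\hat f_k=\sum_a\overline{G_{ka}}f_a$, we have
\[
\sum_{a\ne k}|f_a+\xi G_{ka}f_k|^2=\|f\|^2+2\re\big[\overline{\xi f_k}\,(\hat f_k-\overline{G_{kk}}f_k)\big]+\big(|\xi|^2(1-|G_{kk}|^2)-1\big)|f_k|^2 .
\]
So updating a singleton $r$ and summing over its index inserts a factor $1+Q_r$ in the inner product. The Hermitian form $Q_r$ involves only $f_k$ and $\hat f_k$, its coefficients are bounded, and $\E_\zeta Q_r=0$ by \eqref{xi}. By \eqref{legs}, passing from $f_k$ to $\hat f_k$ amounts to flipping the leg $r$. This is why $\Gamma_n$ includes all sixteen tensors.

The updated sum is therefore
\[
\sum_{I,I',\mathcal S}\Big(y_I,\prod_{r\in \mathcal S}Q_r\,y_{I'}\Big),
\]
where $\mathcal S$ runs over sets of singletons and the indices of pairs avoid $k$. Each term is $\Op(\Gamma_n^2n^{-d})$, with $d=|\mathcal S|+(|I|+|I'|)/2$. The terms with $d\ge3/2$ fit in the error. The others are as follows.
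\begin{enumerate}
\item The term $(y_\emptyset,y_\emptyset)$ is $V+\Op(\Gamma_n^2/n)$. Its mean is $(1-\mathsf p/n)V+\Op(\Gamma_n^2/n^2)$.
\item The terms $(y_\emptyset,Q_ry_\emptyset)$ and $(y_\emptyset,y_r)$ have mean zero.
\item Making a fixed or paired leg $r$ into a singleton adds one block, so $\E_n\|y_r\|^2\prec V^+/n$. This bounds the mean of $(y_r,y_s)$. It also bounds the variance of $(y_\emptyset,y_r)$ by $\Op(VV^+/n)$.
\item If $r,s$ have the same sign, $(y_\emptyset,y_{rs})$ has mean zero by \eqref{xi}.
\item Suppose $r,s$ have opposite signs and do not form a block. Making them into a pair adds one block, since their former partners become singletons. So $\E_n\|y_{rs}\|^2\prec V^+/n^2$, and the mean of $(y_\emptyset,y_{rs})$ is $\Op(\sqrt{VV^+}/n)$.
\item Suppose $\{r,s\}$ is a block. Averaging $y_{rs}$ over $(k,\zeta_k)$ applies the matrix $\frac1n(G^r\circ G^s)^T$, restricted to $B_n$, to the index of that block, up to a factor $1+\Op(1/n)$ in each summand. An entrywise product of contractions is a contraction. So the mean of $2\re(y_\emptyset,y_{rs})$ is at most $2V/n+\Op(\Gamma_n^2/n^2)$.
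\end{enumerate}
Finally, changing the prefactor multiplies the result by $1-(\mathsf p+\mathsf f)/n+O(n^{-2})$. The total coefficient of $V/n$ is $-\mathsf p+2\mathsf p-(\mathsf p+\mathsf f)=-\mathsf f$. The only parts of the increment which can exceed $\Op(\Gamma_n^2/n)$ are the $(y_\emptyset,y_r)$, so the last two claims follow from item 3.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tensor}.}
Suppose that $\Gamma_n^2\prec q+n/N$ for all $n\in[N^\e,n_1]$, where $q$ is deterministic. This holds for $q=1$. We prove the same bound with $q'=N^{-2\fa}+qN^{-\e/2}$ in place of $q$. Finitely many repetitions then give the lemma. Since $\fa\le1/4$, the hypothesis implies $\Gamma_m^2m^{-1/2}\prec q'$.

For a pattern $\pi$ let $\mathsf e=\min(\mathsf f,1)$ and $b_n=q'+\mathsf e\,n/N$. We show $V_n^\pi\prec b_n$ by downward induction on the number of blocks. The induction hypothesis gives $V_m^+\prec b_m$. We have $V^\pi_{n_1}\prec b_{n_1}$, by Lemma \ref{lem:init} if $\mathsf e=0$ and by $\Gamma_{n_1}\prec1$ if $\mathsf e=1$.

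Assume that $V_m^\pi\prec\Theta b_m$ for all $m$ and some deterministic $\Theta\ge1$. This is true for $\Theta=N$. We sum the recursion of Lemma \ref{lem:one} from $n_1$ down to $n$, with $1-\mathsf f/m$ bounded by $1-\mathsf e/m$. The contribution of time $m$ is multiplied by a deterministic weight of order $(n/m)^{\mathsf e}$, and $(n/m)^{\mathsf e}b_m\le b_n$. So the drift errors sum to $\Op(\sqrt\Theta\,b_n)$. The weighted martingale has increments $\Op(q')$ and total conditional variance $\Op(\Theta b_n^2)$. By \eqref{freedman}, $V_n^\pi\prec\sqrt\Theta\,b_n$. Iterating in $\Theta$ gives $V_n^\pi\prec b_n$.

For the pattern with no blocks, $V_n^\pi=n^4|X(a_1,a_2,a_3,a_4)|^2$. Hence $\Gamma_n^2\prec q'+n/N$. \qed

\begin{thebibliography}{99}\small
\bibitem{AF} G. Anderson, B. Farrell, Asymptotically liberating sequences of random unitary matrices, Adv. Math. 255 (2014).
\bibitem{ABB} L.-P. Arguin, D. Belius, P. Bourgade, Maximum of the characteristic polynomial of random unitary matrices, Comm. Math. Phys. 349 (2017).
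\bibitem{ABR} L.-P. Arguin, P. Bourgade, M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture I, II, arXiv:2007.00988, arXiv:2307.00982.
\bibitem{AZ} F. Augeri, O. Zeitouni, Maximum of the characteristic polynomial of random Jacobi matrices, preprint (2025).
\bibitem{BHKY} R. Bauerschmidt, J. Huang, A. Knowles, H.-T. Yau, Bulk eigenvalue statistics for random regular graphs, Ann. Probab. 45 (2017).
\bibitem{BG} G. Berkolaiko, S. Gnutzmann, Quantum graph models of quantum chaos: an introduction and some recent applications, arXiv:2604.12690.
\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, Tail bounds for the Dyson series of random Schr\"odinger equations, arXiv:2502.02566.
\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, J. Eur. Math. Soc. 24 (2022).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
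\bibitem{BHNY} P. Bourgade, C. Hughes, A. Nikeghbali, M. Yor, The characteristic polynomial of a random unitary matrix: a probabilistic approach, Duke Math. J. 145 (2008).
\bibitem{BLZ} P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, Geom. Funct. Anal. 35 (2025).
\bibitem{CepLep} E. C\'epa, D. L\'epingle, Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited, ESAIM Probab. Stat. 5 (2001).
\bibitem{Cha} S. Chatterjee, A simple invariance theorem, arXiv:math/0508213.
\bibitem{CMN} R. Chhaibi, T. Madaule, J. Najnudel, On the maximum of the C$\beta$E field, Duke Math. J. 167 (2018).
\bibitem{CL} G. Cipolloni, B. Landon, Maximum of the characteristic polynomial of i.i.d.\ matrices, Comm. Pure Appl. Math. 78 (2025).
\bibitem{Dyson} F. Dyson, A Brownian-motion model for the eigenvalues of a random matrix, J. Math. Phys. 3 (1962).
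\bibitem{FHK} Y. Fyodorov, G. Hiary, J. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).
\bibitem{GS} S. Gnutzmann, B. Seif, Universal spectral statistics in Wigner--Dyson, chiral and Andreev star graphs I, Phys. Rev. E 69 (2004).
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{HL} J. Huang, B. Landon, Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Related Fields 175 (2019).
\bibitem{JS} J. Junnila, E. Saksman, Uniqueness of critical Gaussian chaos, Electron. J. Probab. 22 (2017).
\bibitem{KS} T. Kottos, U. Smilansky, Periodic orbit theory and spectral statistics for quantum graphs, Ann. Physics 274 (1999).
\bibitem{LN} G. Lambert, J. Najnudel, Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E, arXiv:2407.19817.
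\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette, O. Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.
\bibitem{LLM} B. Landon, P. Lopatto, J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, Ann. Probab. 48 (2020).
\bibitem{MO} A. Maltsev, M. Osman, Mesoscopic linear statistics for two ensembles of random generalised quantum graphs, arXiv:2607.02356.
\bibitem{Meckes} E. Meckes, The Random Matrix Theory of the Classical Compact Groups, Cambridge Univ. Press (2019).
\bibitem{PZ0} E. Paquette, O. Zeitouni, The maximum of the CUE field, Int. Math. Res. Not. (2018).
\bibitem{PZ} E. Paquette, O. Zeitouni, The extremal landscape for the C$\beta$E ensemble, arXiv:2209.06743.
\bibitem{vSW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. 24 (2019).
\bibitem{Tanner} G. Tanner, Unitary-stochastic matrix ensembles and spectral statistics, J. Phys. A 34 (2001).
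\bibitem{Tropp} J. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).
\end{thebibliography}

\end{document}
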